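\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\R}{\mathscr{R}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Fermat's equation of prime-power exponent]{Fermat's equation of prime-power exponent over number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd regular prime and let $N=p^n$. We prove Fermat's Last Theorem with exponent $N$, apart from solutions in roots of unity, over every number field which is tamely ramified at $p$ and whose degree is at most $c_pN/\log N$ and not divisible by $6$. For fixed $p$, this range is optimal up to the factor $\log N$. With no condition on ramification, the same holds up to degree $c_p(N/\log N)^{1/2}$. The constants are explicit.

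Abelian fields and primitive fields are covered even when $6$ divides the degree. These results partially answer a question of Debarre and Klassen. The proof uses a Jacobian whose $p$-power division fields are totally ramified at $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}

Let $N\ge 3$ be odd, and let $F_N$ be the Fermat curve
\[
A_1^N+A_2^N+A_3^N=0.
\]
Put $X=-A_1/A_3$, $Y=-A_2/A_3$ and $x=X^N$, so that $Y^N=1-x$. We call an algebraic point of $F_N$ \emph{trivial} if $A_1A_2A_3=0$, or if $X$ and $Y$ are roots of unity. The second case occurs exactly when $x$ is a primitive sixth root of unity. Permutations of the $A_i$ act on $x$ through the group
\[
\mathfrak S=\Bigl\{x,\ \frac1x,\ 1-x,\ \frac1{1-x},\ \frac{x}{x-1},\ \frac{x-1}{x}\Bigr\}\cong S_3 .
\]

Lines through a rational point of $F_N$ cut out infinitely many points of degree at most $N-1$. Debarre and Klassen \cite{DK} showed that for $N\ge7$ only finitely many points have smaller degree, and they asked for these points to be determined. For prime $N$, the assertion that they all lie on the line $A_1+A_2+A_3=0$ is known as the Debarre--Klassen conjecture. Degree one is the theorem of Wiles \cite{Wiles}. In higher degree, the points have been described in cases such as the following:
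\begin{itemize}
\item $N=5,7,11$ and degree at most $(N-1)/2$ \cite{GR},
\item $N=5$ and degree at most $6$ \cite{KT},
\item $N=7$ and degree at most $5$ \cite{Tz}.
\end{itemize}
See \cite{MT,Kh} for further results with small exponent. The modular method handles large prime exponents over a fixed field which satisfies a suitable condition on $S$-units \cite{FS,FKS}.

We consider the exponents $N=p^n$, for an odd prime $p$. Given $d$, choose $m$ with $p^m\ge\max\{7,d+2\}$. For $n\ge m$, a point of degree $d$ on $F_{p^n}$ maps into a fixed finite subset of $F_{p^m}$, so its height is $O_{p,d}(p^{-n})$. Hence it is trivial once $n$ is large. However, the finiteness in \cite{DK} comes from a theorem of Faltings, and this argument gives no bound for $n$. One expects that it is enough for $N$ to be roughly as large as $d$. We know of no published bound for such $N$ which is polynomial in $d$.

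For a number field $K$, let $w(K)$ be the largest order of a $p$-power root of unity in a completion of $K$ above $p$. Recall that $p$ is \emph{regular} if it does not divide the class number of $\Q(\mu_p)$. Every odd prime below $37$ is regular.

\begin{theorem}\label{thm:main}
Let $p$ be an odd regular prime, let $K$ be a number field of degree $d$, and suppose that
\begin{equation}\label{eq:main}
p^n\ \ge\ 16\max\{p,n\}\cdot d\cdot w(K).
\end{equation}
Then, at any non-trivial point of $F_{p^n}(K)$, the six numbers $\gamma(x)$, $\gamma\in\mathfrak S$, are distinct and conjugate over $\Q$. In particular, the subfield $\Q(x)$ of $K$ has a group of automorphisms isomorphic to $S_3$.
\end{theorem}

Under \eqref{eq:main}, therefore, all points of $F_{p^n}(K)$ are trivial in each of these cases:
\begin{itemize}
\item $6\nmid[K:\Q]$,
\item $K$ lies in an abelian, or more generally nilpotent, extension of $\Q$,
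\item $K$ is primitive, that is, its only subfields are $\Q$ and $K$.
\end{itemize}
For example, $F_{3^{20}}$ has no non-trivial point over any field which is unramified at $3$ and whose degree is at most $10^7$ and not divisible by $6$.

\begin{remark}
Theorem \ref{thm:main} does not fully answer the question of Debarre and Klassen. It leaves open the points with $S_3$-symmetry and the irregular primes, and it is empty for $n=1$. For fixed $p$ and tamely ramified fields, its range is optimal up to a factor $O(\log N)$; see \S\ref{ss:range}.
\end{remark}

Our starting point is McCallum's use of Chabauty's method at the prime $p$ on cyclic quotients of $F_p$ \cite{Mc}. Passing from local to global divisibility, instead of computing a Mordell--Weil group, also goes back to his work; see \cite{St} for a general account. The comparison of congruent effective divisors comes from \cite{Kam,Sik}, and the descent in \S\ref{ss:constraint} and \S\ref{ss:reduction} is modelled on Kummer's. To reach degrees far beyond $p$, we use the curves $y^p=z(1-z^q)$, where $q$ is a power of $p$ chosen according to the solution. On one such curve, Kummer's congruences impose on the logarithm of every rational divisor class a number of explicit conditions proportional to $q$.

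Section \ref{sec:ing} contains the facts we need about cyclotomic fields and $p$-adic integrals. In \S\ref{sec:aux} we study the auxiliary curves and derive the conditions just mentioned. In \S\ref{sec:local} we describe a solution of Fermat's equation at the primes above $p$. The two are compared in \S\ref{sec:proof}, where the theorem is proved.

\subsection{Notations}

Throughout, $p$ is an odd regular prime. We fix an embedding $\overline\Q\subset\C_p$, and $v$ is the valuation with $v(p)=1$. Let $W\subset\C_p$ be the ring of Witt vectors of $\Fb$, and $L$ its fraction field. The Teichm\"uller lift of $\tau\in\Fb$ is $[\tau]$. A bar denotes reduction. We write $\varphi$ for Euler's function and $\partial=T\,d/dT$. Expressions $(1+s)^c$ with $c\in\Q$ always stand for the binomial series.

If $\omega$ is a holomorphic differential on a curve over $\C_p$ and $Z$ is a divisor of degree zero, then $\int_Z\omega$ is the abelian integral, defined by the logarithm of the Jacobian. It is functorial and depends only on the class of $Z$. It vanishes for all $\omega$ if and only if this class is torsion.

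\section{Ingredients from Cyclotomic Fields and $p$-adic Analysis}\label{sec:ing}

\subsection{Regular primes}

Regularity enters only through the following result of Iwasawa; see \cite[Thm.~10.4]{Wa} and its proof, or \cite[\S2]{FKS}.

\begin{proposition}\label{prop:Iw}
Let $M/\Q(\mu_p)$ be a finite Galois extension of $p$-power degree, unramified outside $p$. Then $p$ is totally ramified in $M/\Q$, and the class number of $M$ is prime to $p$.
\end{proposition}

\begin{lemma}\label{lem:kummer}
Let $\zeta\ne1$ be a root of unity of $p$-power order, and let $m$ be a power of $p$. Suppose that $\alpha\in\Q(\zeta)^\times$ has valuation divisible by $m$ at every prime not above $p$, and let $\alpha^*$ be its complex conjugate. Then
\[
\alpha/\alpha^*=\pm\zeta^j\beta^m
\]
for some $j\in\Z$ and some $\beta\in\Q(\zeta)$ which is a unit at $p$.
\end{lemma}

\begin{proof}
Write $(\alpha)=(1-\zeta)^c\mathfrak a^m$. By Proposition \ref{prop:Iw}, $\mathfrak a$ is principal. So $\alpha=\varepsilon(1-\zeta)^c\gamma^m$ with $\varepsilon$ a unit. Both $\varepsilon/\varepsilon^*$ and $(1-\zeta)/(1-\zeta^{-1})$ are roots of unity, and we take $\beta=\gamma/\gamma^*$.
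\end{proof}

If $\zeta$ has order $Q$, we identify $\Z_p[\zeta]/(p)$ with $\F_p[T]/(T-1)^{\varphi(Q)}$ by sending $\zeta$ to $T$.

\subsection{Integrals on small discs}

The next statement needs no hypothesis on the reduction of the curve; see \cite[\S3]{KRZ}.

\begin{proposition}\label{prop:disc}
Let an open subset of a smooth projective analytic curve over $\C_p$ be isomorphic to an open disc. The abelian integral of a holomorphic differential between two points of this disc is given by termwise integration of its power series.
\end{proposition}

Fix an integer $d\ge1$, and set
\[
\R=\Bigl\{\sum_{r\ge0}a_ru^r\in L[[u]] : v(a_r)\ge-\Bigl\lfloor\frac r{3d}\Bigr\rfloor\text{ for all }r\Bigr\}.
\]
This is a $p$-adically complete ring. Its elements converge on the disc $v(u)>1/(3d)$ and take integral values there. Truncation and reduction define a ring homomorphism $\R\to\Fb[u]/(u^d)$ which kills $p\R$. We write $\bar\eta$ for the resulting image of $\eta\in\R\,du$.

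A \emph{cluster} is the multiset $U$ of roots of a monic polynomial in $W[u]$, of degree at most $d$, which is congruent modulo $p$ to a power of $u$. Its elements have valuation at least $1/d$. Put
\[
e_U=\prod_{\alpha\in U}(1-\alpha/u)\in1+p\,u^{-1}W[u^{-1}].
\]
We write $U\equiv U'\pmod{p^k}$ if $e_U\equiv e_{U'}\pmod{p^k}$. This always holds for $k=1$. For a power series $\Psi$, put $\Psi(U)=\sum_{\alpha\in U}\Psi(\alpha)$.

\begin{lemma}\label{lem:cluster}
Suppose $U\equiv U'\pmod{p^k}$, where $k\ge1$, and let $g$ be the reduction of $p^{-k}(e_U-e_{U'})$. Let $\eta\in\R\,du$, and let $\Psi$ be its primitive with $\Psi(0)=0$. Then $p^{-k}\bigl(\Psi(U)-\Psi(U')\bigr)$ lies in $W$, and its reduction is $-\Res_{u=0}(g\bar\eta)$.
\end{lemma}

\begin{proof}
Write $\eta=\sum_{r\ge1}a_{r-1}u^{r-1}du$ and $\log(e_U/e_{U'})=\sum_{r\ge1}b_ru^{-r}$. Then $-rb_r$ is the difference of the $r$-th power sums of $U$ and $U'$. Hence
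\[
\Psi(U)-\Psi(U')=-\sum_{r\ge1}a_{r-1}b_r .
\]
Write $e_U-e_{U'}=p^kA$ and $e_{U'}=1+pB$, where $A,B\in W[u^{-1}]$ have degree at most $d$. The logarithm is a sum of integer multiples of
\[
l^{-1}p^{kl+j}A^lB^j\qquad(l\ge1,\ j\ge0).
\]
Since $p$ is odd, $v(l)\le(l-1)/2$. So such a term has valuation at least $k+(l+j-1)/2$, and it involves $u^{-r}$ only if $(l+j)d\ge r$. Thus $\log(e_U/e_{U'})\equiv p^kA\pmod{p^{k+1}}$, and
\[
v(a_{r-1}b_r)\ \ge\ k+\frac12\Bigl\lfloor\frac{r-1}d\Bigr\rfloor-\Bigl\lfloor\frac{r-1}{3d}\Bigr\rfloor\ \ge\ k+\frac16\Bigl\lfloor\frac{r-1}d\Bigr\rfloor .
\]
The terms with $r>d$ therefore vanish modulo $p^{k+1}$, and the others give the residue.
\end{proof}

\section{Constraints on rational points of an auxiliary Jacobian}\label{sec:aux}

Let $q>1$ be a power of $p$. Let $C=C_q$ be the smooth projective curve over $\Q$ with equation
\[
y^p=z(1-z^q),
\]
and let $J$ be its Jacobian. The map $z$ is totally ramified above $0$, $\infty$ and $\mu_q$, and unramified elsewhere. So $C$ has genus $(p-1)q/2$. We write $\infty$ for the point above $z=\infty$.

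\subsection{Division points}

The $p$-power torsion of $J$ generates a pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$, an instance of the phenomenon studied by Anderson and Ihara \cite{AI}. This has the following consequence.

\begin{proposition}\label{prop:division}
If $P\in J(L)$ and $p^kP\in J(\Q)$ for some $k\ge0$, then $P\in J(\Q)$.
\end{proposition}

\begin{proof}
The point $P$ is algebraic, and $M=\Q(\mu_q,J[p^k],P)$ is Galois over $\Q$. The roots of $z(1-z^q)$ stay distinct in every characteristic other than $p$. So $J$ has good reduction outside $p$, and $M$ is unramified outside $p$.

Let $\zeta_p$ act on $C$ by multiplying $y$. The Tate module $T_pJ$ is free over $\Z_p[\zeta_p]$, and the absolute Galois group of $\Q(\mu_q)$ acts on it linearly. The group $J[1-\zeta_p]$ is generated by differences of ramification points \cite[\S3]{Sch}, and these are defined over $\Q(\mu_q)$. The action is thus trivial modulo $1-\zeta_p$, so its image is a pro-$p$ group. Adjoining $P$ gives a further extension whose group embeds in $J[p^k]$. Hence $[M:\Q(\mu_p)]$ is a power of $p$.

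By Proposition \ref{prop:Iw}, the inertia group at $p$ is the whole Galois group of $M/\Q$. It fixes $P$, because $P\in J(L)$.
\end{proof}

\subsection{The special fiber}

Put $z'=1/z$ and $y'=z^{q/p}/y$. The equations
\[
y^p=z(1-z^q),\qquad y'^p=\frac{z'}{z'^q-1}
\]
define two charts of a model $\mathcal C$ of $C$ which is finite and flat over $\P^1_{\Z_p}$. Differentiation with respect to $z$ and $z'$ shows that $\mathcal C$ is smooth except at the point $\bar z=1$ of the special fiber. This fiber is geometrically integral. Its normalization is the $t$-line, with
\[
z=t^p,\qquad y=t(1-t^q),
\]
and the normalization map is bijective. Hence $\mathcal J=\Pic^0_{\mathcal C/\Z_p}$ is a smooth separated group scheme with generic fiber $J$ and unipotent special fiber \cite[\S\S9.2--9.3]{BLR}. Fix a power $p^m$ which kills this special fiber.

Let $\mathfrak U$ be the open formal subscheme $\bar z\ne1$ of the completion of $\mathcal C$. It is smooth and affine, with special fiber $\P^1_t-\{1\}$. Let $\mathbb D$ be its rigid generic fiber.

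Let $I$ be the set of integers $r=pa+b$ with $a\ge0$, $0<b<p$ and $r<q(p-b)$. For $r\in I$, set
\[
\omega_r=\frac{z^ay^b}{p(1-z^q)}\,\frac{dz}z,\qquad
\bar\omega_r=\frac{t^r}{(1-t^q)^{p-b}}\,\frac{dt}t .
\]
The orders of $\omega_r$ above $z=0$, $z\in\mu_q$ and $z=\infty$ are $r-1$, $b-1$ and $q(p-b)-r-1$. As $\#I=(p-1)q/2$, the $\omega_r$ form a basis of the holomorphic differentials on $C$. The $\bar\omega_r$ are regular away from $t=1$, and they are linearly independent, having distinct orders at $t=0$. We write
\[
\log P=\Bigl(\int_P\omega_r\Bigr)_{r\in I}\qquad(P\in J(\C_p)).
\]

\begin{lemma}\label{lem:primitive}
For $r\in I$ there is a function $\Phi_r\in\mathcal O(\mathfrak U)$ such that
\[
\int_{Q'}^{Q}\omega_r=\Phi_r(Q)-\Phi_r(Q')\quad(Q,Q'\in\mathbb D(\C_p)),\qquad
\bar\Phi_r=\frac{t^r}{r(1-t^q)^{p-b}} .
\]
\end{lemma}

\begin{proof}
Put $x=z^q$ and $s=(r-(r+bq)x)^{-1}\in\mathcal O(\mathfrak U)$. A function $z^ay^bS(x)$ has differential $\omega_r$ exactly when
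\[
S+pq\,\mathscr DS=s,\qquad\text{where}\quad
\mathscr D=s\,x(1-x)\frac d{dx}=(r+bq)\,s^3x(1-x)\frac d{ds}.
\]
As $r+bq$ is a $p$-adic unit, $s^2x(1-x)\in\Z_p[s]$. So $\mathscr D$ preserves $s\Z_p[s]$, and $S=\sum_{k\ge0}(-pq\mathscr D)^ks$ is a solution lying in $s(1+p\Z_p\langle s\rangle)$. The function $z^ay^bs$ is regular on $\mathfrak U$: in the second chart it is a unit times $y'^{\,q(p-b)-r}$. Thus $\Phi_r=z^ay^bS$ lies in $\mathcal O(\mathfrak U)$ and has the stated reduction.

The morphism $Q\mapsto p^m[Q-\infty]$ from $\mathfrak U$ to $\mathcal J$ is zero on the special fiber. Its coordinates in the formal group therefore lie in $p\,\mathcal O(\mathfrak U)$, where the logarithm converges. So $Q\mapsto\int_\infty^Q\omega_r$ is a rigid function on the connected space $\mathbb D$. It has differential $\omega_r$, so it differs from $\Phi_r$ by a constant.
\end{proof}

\begin{lemma}\label{lem:onto}
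Every $\lambda\in W^I$ is the logarithm of a point of $\mathcal J(W)$.
\end{lemma}

\begin{proof}
Consider the map
\[
(\P^1-\{1\})^{\#I}\longrightarrow\mathbb A^I,\qquad(t_j)_j\longmapsto\Bigl(\sum_j\bar\Phi_r(t_j)\Bigr)_{r}.
\]
It is generically \'etale, since the $d\bar\Phi_r=\bar\omega_r$ are linearly independent. Its image contains a dense open set, so every element of $\Fb^{\,I}$ is a difference of two of its values. Lifting the points to $\mathfrak U(W)$ gives $P_0\in\mathcal J(W)$ with $\lambda-\log P_0\in pW^I$. Repeating this, we get $\lambda=\sum_{j\ge0}p^j\log P_j$. The series $\sum p^jP_j$ converges in $\mathcal J(W)$, because $p^m\mathcal J(W)$ lies in the formal group.
\end{proof}

\subsection{Kummer's congruences for logarithms}\label{ss:constraint}

For $0<\rho<q$ with $p\nmid\rho$, set
\[
\nu_\rho=\frac{t^\rho}{1-t^q}\,\frac{dt}t .
\]
Let $b$ be the least positive residue of $\rho$ modulo $p$. Multiplying numerator and denominator by $(1-t^q)^{p-b-1}$ shows that $\nu_\rho$ is a linear combination of the $\bar\omega_r$ with $r\equiv\rho\pmod q$. The same combination of the $\bar\Phi_r$ equals
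\begin{equation}\label{eq:nuprim}
\frac{t^\rho}{\rho(1-t^q)} .
\end{equation}
We regard the reduction $\bar\lambda$ of a vector $\lambda\in W^I$ as the linear form $\bar\omega_r\mapsto\bar\lambda_r$ on the span of the $\bar\omega_r$.

\begin{proposition}\label{prop:constraint}
Let $Z\in J(\Q)$, and suppose that $\log Z=p^s\lambda$ with $s\ge0$ and $\lambda\in W^I$. Then
\[
\sum_{\substack{0<\rho<q\\ p\nmid\rho}}\rho^2\,\bar\lambda(\nu_\rho)\,(T^\rho-T^{-\rho})\equiv0\pmod{(T-1)^{\varphi(q)-2}} .
\]
\end{proposition}

\begin{proof}
We are free to multiply $Z$ and $\lambda$ by an integer prime to $p$. Choose $P\in\mathcal J(W)$ with $\log P=\lambda$. Then $p^sP-Z$ is torsion, and we may assume that its order is a power of $p$. Proposition \ref{prop:division} now shows that $P\in J(\Q)$. In particular $P\in\mathcal J(\Z_p)$, so $P$ is the class of a line bundle $\mathscr M$ on $\mathcal C$.

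We first represent $P$ by a divisor with good reduction. For large $l$, the bundles $\mathscr M(l\infty)$ and $\mathcal O(l\infty)$ are very ample on the special fiber and have no $H^1$ there. Take a sufficiently large extension of $\F_p$ of degree prime to $p$. Over it, by Bertini's theorem, each bundle has a section with simple zeros avoiding $t=0,1,\infty$. Lift these two sections, subtract their divisors, and take the trace to $\Q_p$. After multiplying $P$ by the degree of the extension, we obtain a $\Q_p$-rational divisor
\[
E=\sum_jn_jP_j,\qquad P_j\in\mathfrak U(W),
\]
in the class $P$. Here $P_j$ reduces to some $t_j\ne0,1,\infty$. Put $z_j=z(P_j)$ and
\[
f(T)=\prod_j(1-Tz_j)^{n_j}\in\Z_p[[T-1]]^\times .
\]

Next, let $E_0$ be a $\Q$-rational divisor in the class $P$ which avoids the ramification points. Let $\zeta$ have order $q$, and let $\alpha\in\Q(\zeta)^\times$ be the value of the function $1-\zeta z$ on $E_0$. Consider a point of $E_0$, and a normalized valuation $\ord$, not above $p$, of the field generated by that point and $\zeta$. If $\ord(z)<0$, then $\ord(1-\zeta z)=\ord(z)$, and $(q+1)\ord(z)=p\ord(y)$. If $\ord(1-\zeta z)>0$, then $\ord(1-\zeta z)=p\ord(y)$. So $p$ divides $\ord(1-\zeta z)$ in all cases. Taking norms, we see that Lemma \ref{lem:kummer} applies to $\alpha$ with exponent $p$.

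The divisor of $1-\zeta z$ is $p\bigl((\zeta^{-1},0)-\infty\bigr)$. By Weil reciprocity, $f(\zeta)/\alpha$ is a $p$-th power in $\Q_p(\zeta)$. Hence $f(\zeta)/f(\zeta^{-1})=\pm\zeta^e\beta^p$ with $e\in\Z$ and $\beta\in\Z_p[\zeta]^\times$. Modulo $p$, this says that
\[
\bar f(T)/\bar f(T^{-1})\equiv\pm T^eB(T)^p\pmod{(T-1)^{\varphi(q)}}
\]
for some unit $B$. Put $c=-\partial\bar f/\bar f$. Taking the logarithmic derivative, and then applying $\partial$ again, gives
\begin{equation}\label{eq:dc}
(\partial c)(T)-(\partial c)(T^{-1})\equiv0\pmod{(T-1)^{\varphi(q)-2}} .
\end{equation}

Finally, modulo the $\partial$-stable ideal $(T^q-1)$ we have
\[
c(T)=\sum_jn_j\frac{T\bar z_j}{1-T\bar z_j}\equiv\sum_{\rho=1}^qc_\rho T^\rho,
\qquad c_\rho=\sum_jn_j\frac{\bar z_j^{\,\rho}}{1-\bar z_j^{\,q}} .
\]
Now $\bar z_j=t_j^p$, and the reduction of $E$ is stable under Frobenius. So we may replace $\bar z_j$ by $t_j$ in $c_\rho$. By Lemma \ref{lem:primitive} and \eqref{eq:nuprim}, $c_\rho=\rho\,\bar\lambda(\nu_\rho)$ whenever $p\nmid\rho$. The terms with $p\mid\rho$ are killed by $\partial$, so \eqref{eq:dc} is the assertion.
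\end{proof}

\section{Solutions of Fermat's equation near $p$}\label{sec:local}

\subsection{A normalization}

Let $K$ have degree $d$, let $N=p^n$, and let $P\in F_N(K)$ satisfy $A_1A_2A_3\ne0$. We work under two assumptions. The first is
\begin{equation}
\boxed{\ N\ge16\max\{p,n\}\,d.\ }\tag{A1}\label{A1}
\end{equation}
The second is required at every conjugate of $P$ and for every ordering of the three coordinates:
\begin{equation}
\boxed{\ \text{if } v(Y)>0,\text{ then } X=(1-Y^N)^{1/N}.\ }\tag{A2}\label{A2}
\end{equation}
The series converges, because $v(Y)>0$ implies $v(Y^N)\ge N/d\ge16n$.

\begin{lemma}\label{lem:normalize}
Suppose \eqref{eq:main} holds, and put $w=w(K)$. Then the point $(A_1^w:A_2^w:A_3^w)$ of $F_{N/w}(K)$ satisfies \eqref{A1} and \eqref{A2} for the exponent $N/w$. It has the same value of $x$ as $P$.
\end{lemma}

\begin{proof}
Only \eqref{A2} needs comment. If $v(Y)>0$, then $(1-Y^N)^{1/N}$ lies in the corresponding completion of $K$. It differs from $X$ by an $N$-th root of unity in that completion, and the $w$-th power of this root of unity is $1$.
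\end{proof}

From now on we assume \eqref{A1} and \eqref{A2}. Let $D=\sum_\sigma P^\sigma$, summed over the $d$ embeddings of $K$ into $\overline\Q$. Let
\[
\iota(X,Y)=(1/X,\,-Y/X)
\]
be the involution exchanging $A_1$ and $A_3$. A point \emph{lies over} $\tau\in\P^1(\Fb)$ if $\bar X=\tau$, in which case $\bar Y=1-\tau$. Let $m_\tau$ be the number of points of $D$ over $\tau$, counted with multiplicity.

\subsection{Symmetry of the reduction}\label{ss:reduction}

\begin{proposition}\label{prop:reduction}
We have $m_\tau=m_{1/\tau}$ for all $\tau\in\Fb^\times$.
\end{proposition}

\begin{proof}
Let $\zeta$ have order $N$. Let $\ord$ be a normalized valuation, not above $p$, of a field factor of $K\otimes\Q(\zeta)$. The integer $\ord(1-\zeta X)+\max\{0,-\ord(X)\}$ vanishes unless $\ord(1-\zeta X)>0$, and then it equals $\ord(1-X^N)=N\ord(Y)$. So Lemma \ref{lem:kummer} applies, with exponent $N$, to a rational multiple of $\prod_\sigma(1-\zeta X^\sigma)$. This gives
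\begin{equation}\label{eq:first}
\prod_\sigma\frac{1-\zeta X^\sigma}{1-\zeta^{-1}X^\sigma}=\pm\zeta^j\beta^N,\qquad\beta\in\Z_p[\zeta]^\times .
\end{equation}
Here $\beta^N$ is congruent to an integer modulo $p$. If $P^\sigma$ lies over $1$, then $v(X^\sigma-1)\ge N/d-n\ge2$ by \eqref{A2}. The corresponding factor is therefore congruent to $-\zeta$ modulo $p$.

The product of the other factors is $h(\zeta)$, where $h\in\Z_p[[T-1]]^\times$ is obtained by writing $T$ for $\zeta$. Its reduction
\[
\bar h(T)=T^{2m_\infty}\prod_{\tau\ne0,1,\infty}\Bigl(\frac{1-\tau T}{1-\tau/T}\Bigr)^{m_\tau}
\]
has degree at most $2d$, and $\bar h(1)=1$. By \eqref{eq:first}, $\bar h$ is congruent to a power of $T$ modulo $(T-1)^{\varphi(N)}$. Hence $\bar h(T^2)/\bar h(T)^2-1$ vanishes at $T=1$ to order at least $\varphi(N)>8d$. Its degree is at most $8d$, so it is zero.

Thus the orders $o(\tau)=\ord_\tau\bar h=m_{1/\tau}-m_\tau$ satisfy $o(\tau^2)=2o(\tau)$ on $\Fb^\times$. Choosing $\tau$ with $|o(\tau)|$ maximal shows that they all vanish.
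\end{proof}

\subsection{Local expansions}

Let $i\ge0$ be such that $q=N/p^{i+1}>1$. There is a morphism
\[
\pi\colon F_N\to C_q,\qquad z=X^{p^{i+1}},\quad y=X^{p^i}Y^{N/p}.
\]
For $r=pa+b\in I$ we have $\pi^*\omega_r=p^i\eta_r$, where
\[
\eta_r=X^{p^ir}\,Y^{(b-p)N/p}\,\frac{dX}X .
\]
On the $X$-line over $\Fb$, set
\[
\varepsilon_r=\frac{X^{p^ir}}{(1-X^{N/p})^{p-b}}\,\frac{dX}X .
\]
This differential is regular away from $X=1$. We use the local parameters
\[
u_0=X,\qquad u_1=Y,\qquad u_\infty=1/X,\qquad u_\tau=X/[\tau]-1\quad(\tau\ne0,1,\infty).
\]
Let $c_0,c_1,c_\infty$ be the rational points with $A_1A_2A_3=0$ lying over $0,1,\infty$. Let $\Sigma$ consist of these three points and the points of $D+\iota D$. Finally, put
\[
\vartheta(u)=-u(1-u^N)^{-1/N}.
\]

\begin{lemma}\label{lem:expansion}
Fix $r\in I$, and suppose that some point of $\Sigma$ lies over $\tau$. There is a series $\Psi_\tau$, with $\Psi_\tau(0)=0$ and $d\Psi_\tau\in\R\,du$, such that
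\[
\int_{Q'}^Q\eta_r=\Psi_\tau(u_\tau(Q))-\Psi_\tau(u_\tau(Q'))
\]
for all $Q,Q'\in\Sigma$ over $\tau$. Moreover:
\begin{enumerate}[(a)]
\item If $\tau\ne1$, then $\overline{d\Psi_\tau}$ is the expansion of $\varepsilon_r$ at $\tau$, modulo $u^d$.
\item We have $d(\Psi_1\circ\vartheta)\in\R\,du$, and $\overline{d\Psi_1}=\overline{d(\Psi_1\circ\vartheta)}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $v\binom{p^k}{j}=k-v(j)$ for $0<j\le p^k$, and $v\binom{c/N}{l}\ge-l(n+1)$ for $c\in\Z$. By \eqref{A1} these give
\begin{gather*}
u^N\in p^2\R,\qquad(1+u)^N\in1+p^2\R,\qquad(1+u)^{N/p}\in1+p\R,\\
(1-u^N)^{c/N}\in\R^\times\quad(c\in\Z).
\end{gather*}
Also, $(1+S)^{1/p}\in1+p\R$ whenever $S\in p^2\R$.

Suppose $\tau\ne1$, and write $u=u_\tau$. We express $Y^{N/p}$ in terms of $u$ at the points of $\Sigma$ over $\tau$. By \eqref{A2},
\[
Y^{N/p}=(1-u^N)^{1/p}\quad(\tau=0),\qquad Y^{N/p}=-u^{-N/p}(1-u^N)^{1/p}\quad(\tau=\infty).
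\]
For other $\tau$, such a point has $X=[\tau](1+u)$ and $Y=[1-\tau](1+u')$, where $v(u),v(u')\ge1/d$. Therefore
\[
X^N\equiv[\tau]^N,\quad Y^N\equiv[1-\tau]^N\pmod{p^2},\qquad Y^{N/p}\equiv[1-\tau]^{N/p}\pmod p .
\]
The first two congruences show that $[\tau]^N+[1-\tau]^N\equiv1\pmod{p^2}$. Hence
\[
1-[\tau]^N(1+u)^N=[1-\tau]^N(1+S(u))\qquad\text{with }S\in p^2\R .
\]
The $p$-th roots of unity are distinct modulo $p$, so the third congruence gives $Y^{N/p}=[1-\tau]^{N/p}(1+S(u))^{1/p}$.

In each of the three cases, these formulas for $X$ and $Y^{N/p}$ define an analytic map $u\mapsto(z,y)$ from the disc $v(u)>1/(3d)$ to $\mathbb D$. It sends $u_\tau(Q)$ to $\pi(Q)$ for each $Q\in\Sigma$ over $\tau$. Let $\Psi_\tau$ be the pullback of $p^{-i}\Phi_r$, minus its constant term. Lemma \ref{lem:primitive} gives the formula for the integral. The differential $d\Psi_\tau$ is obtained by substituting our formulas into $\eta_r$, so it lies in $\R\,du$. In each case the expression for $Y^{N/p}$ is $1-X^{N/p}$ times an element of $1+p\R$, which proves (a).

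For $\tau=1$, the map $u\mapsto((1-u^N)^{1/N},u)$ identifies the disc $v(u)>1/(3d)$ with an open subset of $F_N$. By \eqref{A2} this subset contains the points of $\Sigma$ over $1$, and $\iota$ acts on it by $\vartheta$. Proposition \ref{prop:disc} provides $\Psi_1$. Both $\eta_r$ and $\iota^*\eta_r$ have expansions of the form
\[
\pm(1-u^N)^{c/N}\,u^{bN/p-1}\,du,\qquad c\in\Z .
\]
Since $N/p-1\ge d$, this proves (b).
\end{proof}

\section{Main Results}\label{sec:proof}

\subsection{Symmetry of the conjugates}

\begin{theorem}\label{thm:sym}
Under \eqref{A1} and \eqref{A2}, the multiset $\{X^\sigma\}_\sigma$ is stable under inversion.
\end{theorem}

\begin{proof}
For each $\tau$, let $U_\tau$ and $U'_\tau$ be the multisets of values of $u_\tau$ at the points over $\tau$ of $D$ and of $\iota D$, respectively. They are stable under inertia, so they are clusters. Let $k(X)\in\{1,2,\dots,\infty\}$ be the supremum of the $k$ for which
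\[
U_\tau\equiv U'_\tau\pmod{p^k}\qquad\text{for all }\tau\ne1 .
\]
This depends only on the multiset $\{X^\sigma\}$, and $k(1/X)=k(X)$. Define $k(Y)$ and $k(-X/Y)$ in the same way, by permuting the coordinates. We must show that the minimum $k$ of these three numbers is infinite.

By \eqref{A2}, we have $-X/Y=\vartheta(X)$ over $0$, $-Y/X=\vartheta(Y)$ over $1$, and $1/Y=\vartheta(1/X)$ over $\infty$. Compare the values of positive valuation of each of the functions $X$, $Y$, $-X/Y$ with those of its reciprocal. This gives
\begin{equation}\label{eq:chain}
U_0\equiv U_\infty,\qquad U_1\equiv\vartheta U_\infty,\qquad\vartheta U_0\equiv\vartheta U_1\pmod{p^k}.
\end{equation}
If $k=\infty$, these are equalities, so $U_1=\vartheta U_1=U'_1$. For $\tau\ne1$ we also have $U_\tau=U'_\tau$; when $\tau\ne0,\infty$, Proposition \ref{prop:reduction} takes care of any zero entries. The theorem follows in this case.

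Suppose instead that $k<\infty$. After permuting the coordinates, we may assume $k=k(X)$. We derive a contradiction in three steps.

\smallskip\noindent\emph{Step 1: choice of the auxiliary curve.}
For $\tau\ne1$, view $u_\tau$ as a function on the $X$-line, and let $g_\tau$ be the reduction of $p^{-k}(e_{U_\tau}-e_{U'_\tau})$. It is a polynomial in $1/u_\tau$ without constant term, so its only possible pole is $\tau$. Put $g=\sum_{\tau\ne1}g_\tau\in\Fb(X)$. By the choice of $k$, the function $g$ is not constant. It is regular at $1$ and has degree at most $2d$.

By Proposition \ref{prop:reduction}, the function $R=\prod_{\tau\ne1}e_{U_\tau}/e_{U'_\tau}$ of $X$ has divisor
\[
\sum_{\bar X^\sigma\ne1}\bigl((X^\sigma)-(1/X^\sigma)\bigr)-(m_0-m_\infty)\bigl((0)-(\infty)\bigr).
\]
Hence $R(X)R(1/X)$ is constant. In $W[[X-1]]$ we have $R\equiv1+p^kg\pmod{p^{k+1}}$. So $g(X)+g(1/X)$ is constant as well.

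Write $g(X)=G(X^{p^i})$ with $\partial G\ne0$, and put $\delta=\deg G$. Then $1\le\delta\le2d/p^i$, and
\begin{equation}\label{eq:odd}
G(T)+G(1/T)\text{ is constant.}
\end{equation}
With this value of $i$, assumption \eqref{A1} gives
\begin{equation}\label{eq:q}
q:=N/p^{i+1}\ \ge\ 16d/p^i\ \ge\ 8\delta .
\end{equation}
So the map $\pi\colon F_N\to C_q$ is defined. Let $Z\in J(\Q)$ be the class of $\pi_*(D-\iota D)$.

\smallskip\noindent\emph{Step 2: the logarithm of $Z$.}
Fix $r\in I$. The divisor $\pi(c_0)-\pi(c_\infty)=(0,0)-\infty$ is torsion. Thus Proposition \ref{prop:reduction} and Lemma \ref{lem:expansion} give
\[
p^{-i}\int_Z\omega_r=\sum_\tau\bigl(\Psi_\tau(U_\tau)-\Psi_\tau(U'_\tau)\bigr).
\]
Since $U_1'=\vartheta U_1$, the term $\tau=1$ is the sum of the three differences
\begin{gather*}
\Psi_1(U_1)-\Psi_1(\vartheta U_\infty),\qquad
(\Psi_1\circ\vartheta)(U_\infty)-(\Psi_1\circ\vartheta)(U_0),\\
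\Psi_1(\vartheta U_0)-\Psi_1(\vartheta U_1).
\end{gather*}
Each lies in $p^{k+1}W$, by \eqref{eq:chain} and Lemmas \ref{lem:cluster} and \ref{lem:expansion}(b). The other terms are computed by Lemmas \ref{lem:cluster} and \ref{lem:expansion}(a). We find that $\log Z=p^{k+i}\lambda$ with $\lambda\in W^I$, and by the residue theorem,
\[
\bar\lambda(\bar\omega_r)=-\sum_{\tau\ne1}\Res_\tau(g\,\varepsilon_r)=\Res_1(g\,\varepsilon_r).
\]
Set $Q=N/p$. Substituting $t=X^{p^i}$ in the coefficient of $dt/t$ in $\bar\omega_r$ gives the coefficient of $dX/X$ in $\varepsilon_r$. So by linearity,
\[
\bar\lambda(\nu_\rho)=\Res_1\Bigl(g(X)\,\frac{X^{p^i\rho}}{1-X^Q}\,\frac{dX}X\Bigr).
\]
The residue at $1$ of $X^s(1-X^Q)^{-1}dX/X$ depends only on $s$ modulo $Q$. By the residue theorem, it is $-1$ for $s=0$ and $0$ for $0<s<Q$. Write
\[
G(T)\equiv\sum_{s\bmod q}G_sT^s\pmod{(T-1)^q}.
\]
Then $g(X)\equiv\sum_sG_sX^{p^is}\pmod{(X-1)^Q}$, and we conclude that
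\[
\bar\lambda(\nu_\rho)=-G_{-\rho}.
\]

\smallskip\noindent\emph{Step 3: the contradiction.}
We have $\partial^2G\equiv\sum_ss^2G_sT^s\pmod{(T-1)^q}$. Proposition \ref{prop:constraint} therefore says that
\[
(\partial^2G)(T)-(\partial^2G)(1/T)\equiv0\pmod{(T-1)^{\varphi(q)-2}} .
\]
By \eqref{eq:odd}, the left side equals $2\,\partial^2G$. This function is not zero, because $\partial^pG=\partial G\ne0$. Applying $\partial$ creates no new poles and raises the order of each pole by at most one, so $\partial^2G$ has degree at most $3\delta$. Hence
\[
\varphi(q)\le3\delta+2\le5\delta .
\]
But \eqref{eq:q} gives $\varphi(q)\ge2q/3\ge16\delta/3$, a contradiction.
\end{proof}

\subsection{Fermat's equation over number fields}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a non-trivial point of $F_{p^n}(K)$. Its invariant $x$ is not $0$, $1$, $\infty$ or a primitive sixth root of unity. Nor is it $-1$, $2$ or $1/2$. In those cases $2$ would be a $p^n$-th power in $K$, which is impossible as $p^n>d$. So $x$ has trivial stabilizer in $\mathfrak S$.

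By Lemma \ref{lem:normalize}, we may assume \eqref{A1} and \eqref{A2} without changing $x$. Apply Theorem \ref{thm:sym} to $X$ and, by symmetry, to $Y$. The set of conjugates of $x$ is then stable under $x\mapsto1/x$ and under $x\mapsto1-1/(1-x)$. These two maps generate $\mathfrak S$, so every $\gamma(x)$ is conjugate to $x$. The assignments $x\mapsto\gamma(x)$ are therefore six distinct automorphisms of $\Q(x)$, and they form a group isomorphic to $S_3$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $K$ be a number field of degree $d$. Suppose that $6\nmid d$, or that $K$ lies in a nilpotent extension of $\Q$, or that $K$ is primitive. Put $\kappa=\max\{p,n\}$. Then every point of $F_{p^n}(K)$ is trivial in each of the following cases:
\begin{enumerate}[(a)]
\item $p$ is unramified in $K$ and $d\le p^n/(16\kappa)$;
\item $p$ is tamely ramified in $K$ and $d\le p^{n-1}/(16\kappa)$;
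\item $d^2\le p^n/(24\kappa)$.
\end{enumerate}
If moreover $\sqrt{-3}\notin K$, every point satisfies $A_1A_2A_3=0$.
\end{corollary}

\begin{proof}
In case (a) we have $w(K)=1$, and in case (b) we have $w(K)\le p$. In general $\varphi(w(K))\le d$, so $w(K)\le3d/2$. Thus \eqref{eq:main} holds in all three cases.

A subfield of $K$ with $S_3$ among its groups of automorphisms has degree divisible by $6$. It has a proper subfield other than $\Q$, and $S_3$ is a subquotient of the Galois group of its normal closure. Each hypothesis on $K$ rules out such a subfield, so Theorem \ref{thm:main} applies. For the last assertion, note that a trivial point with $A_1A_2A_3\ne0$ has $\Q(x)=\Q(\sqrt{-3})$.
\end{proof}

\subsection{The range of degrees}\label{ss:range}

For fixed $p$, the bound in Corollary \ref{cor:main}(b) is of the order $N/\log N$. We show that Theorem \ref{thm:main} fails for some tamely ramified field of degree less than $N$.

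Intersect $F_N$ with the line $X=p^{-l}(1-Y)$, where $l$ is large. At the intersection points other than $c_0$, the number $s=1-Y$ satisfies
\[
s^{N-1}=p^{lN}\,\frac{1-(1-s)^N}{s}=p^{lN}\Bigl(N-\binom N2s+\cdots\Bigr).
\]
Choose $s_0$ with $s_0^{N-1}=Np^{lN}$. By Hensel's lemma, the $N-1$ roots are close to the numbers $\xi s_0$, $\xi\in\mu_{N-1}$, and they lie in the tamely ramified field $\Q_p(s_0,\mu_{N-1})$. So any root generates a number field of degree less than $N$ which is tamely ramified at $p$. All conjugates of the corresponding $x=1-(1-s)^N$ have positive valuation, and $x\ne0$. The point is therefore non-trivial, and $x$ is not conjugate to $1/x$.

\begin{thebibliography}{KRZ16}

\bibitem[AI88]{AI} G.~Anderson and Y.~Ihara, \emph{Pro-$\ell$ branched coverings of $\P^1$ and higher circular $\ell$-units}, Ann. of Math. \textbf{128} (1988), 271--293.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron Models}, Springer, 1990.

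\bibitem[DK94]{DK} O.~Debarre and M.~Klassen, \emph{Points of low degree on smooth plane curves}, J. Reine Angew. Math. \textbf{446} (1994), 81--87.

\bibitem[FKS20]{FKS} N.~Freitas, A.~Kraus and S.~Siksek, \emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv. Math. \textbf{363} (2020), 106964.

\bibitem[FS15]{FS} N.~Freitas and S.~Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015), 1395--1415.

\bibitem[GR78]{GR} B.~Gross and D.~Rohrlich, \emph{Some results on the Mordell--Weil group of the Jacobian of the Fermat curve}, Invent. Math. \textbf{44} (1978), 201--224.

\bibitem[Kam92]{Kam} S.~Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. \textbf{109} (1992), 221--229.

\bibitem[KRZ16]{KRZ} E.~Katz, J.~Rabinoff and D.~Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

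\bibitem[Kha26]{Kh} M.~Khawaja, \emph{Primitive points on some low degree Fermat curves}, arXiv:2603.15065.

\bibitem[KT97]{KT} M.~Klassen and P.~Tzermias, \emph{Algebraic points of low degree on the Fermat quintic}, Acta Arith. \textbf{82} (1997), 393--401.

\bibitem[McC94]{Mc} W.~McCallum, \emph{On the method of Coleman and Chabauty}, Math. Ann. \textbf{299} (1994), 565--596.

\bibitem[MT02]{MT} W.~McCallum and P.~Tzermias, \emph{On Shafarevich--Tate groups and the arithmetic of Fermat curves}, arXiv:math/0210483.

\bibitem[Sch98]{Sch} E.~Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve}, Math. Ann. \textbf{310} (1998), 447--471.

\bibitem[Sik09]{Sik} S.~Siksek, \emph{Chabauty for symmetric powers of curves}, Algebra Number Theory \textbf{3} (2009), 209--236.

\bibitem[Sto15]{St} M.~Stoll, \emph{Chabauty without the Mordell--Weil group}, arXiv:1506.04286.

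\bibitem[Tze98]{Tz} P.~Tzermias, \emph{Algebraic points of low degree on the Fermat curve of degree seven}, Manuscripta Math. \textbf{97} (1998), 483--488.

\bibitem[Was97]{Wa} L.~Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\bibitem[Wil95]{Wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. \textbf{141} (1995), 443--551.

\end{thebibliography}

\end{document}
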